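\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\T}{\mathbb{T}}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\sgn}{\mathrm{sgn}}

\newtheorem{theorem}{\textbf{Theorem}}[section]
\newtheorem{lemma}{\textbf{Lemma}}[section]
\newtheorem{corollary}{\textbf{Corollary}}[section]
\newtheorem{proposition}{\textbf{Proposition}}[section]
\newtheorem{remark}{\textbf{Remark}}[section]
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1\ }}{\hspace*{\fill}$\Box$\medskip}

\begin{document}
\title{On Singularity Formation from Generic Data in the Generalized Constantin--Lax--Majda Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the generalized Constantin--Lax--Majda model on the circle, in which a parameter $a$ measures the strength of convection relative to vortex stretching. Our main result is that for every $0<a<1$, every smooth initial vorticity with zero mean and simple zeros develops a finite time singularity. The data need no symmetry, no sign pattern, no size condition and no closeness to a profile. Blowup therefore occurs on an open and dense set of smooth mean-zero data. We also show that the singularity forms at a zero of the vorticity, that convection never brings it forward in time, and that nowhere vanishing data give global smooth solutions.
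\end{abstract}

\section{Introduction}

Singularity formation in incompressible flows is decided by a competition between vortex stretching and convection. Recent constructions give smooth data for which the 3D Euler equations break down \cite{ABC26,Zheng26}, but these data are chosen with great care. It is a separate problem to decide whether a given datum, or a typical one, leads to a singularity. This is difficult even for one-dimensional models, once both effects are present and act against each other.

The standard model of this competition was proposed by Okamoto, Sakajo and Wunsch \cite{OSW08}. It is known as the generalized Constantin--Lax--Majda (gCLM) model:
\begin{equation}\label{gclm}
\om_t+a\,u\,\om_x=u_x\,\om,\qquad u_x=H\om,\qquad x\in\T=\mathbb{R}/2\pi\mathbb{Z}.
\end{equation}
Here $H$ is the Hilbert transform, and $u$ is normalized to have zero mean. Any other normalization changes the solution by a time-dependent translation. For $a=0$ there is no convection, and Constantin, Lax and Majda \cite{CLM85} solved the equation explicitly. For mean-zero data, their formula shows that the singularity comes from the zeros of $\om_0$ at which $H\om_0>0$, and every nontrivial datum has such a zero. For $a=1$ we obtain the De Gregorio model \cite{DG90}, which has the stable steady state $-\sin x$ \cite{JSS19,LLR20}.

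It was conjectured that smooth solutions can blow up for every $a<1$; see \cite{LSS21,Chen21} and the references there. Hou, Qin and Song \cite{HQS26} have just confirmed this. They showed that a finite inverse moment of the vorticity gives blowup for every $0<a<1$, in particular for $\om_0=-\sin x$. As far as we know, all the blowup results for $0<a<1$, including this one, concern either odd data with a fixed sign on a half period, or data close to a special profile. They leave open what happens to a general datum, and in particular whether blowup is typical.

In this paper we answer this question for the whole range $0<a<1$. We say that a zero of $\om_0$ has order $k$ if the $k$-th derivative is the first one that does not vanish there. Our main result is the following.

\begin{theorem}\label{main}
Let $0<a<1$, and let $\om_0\in C^\infty(\T)$ have zero mean. Assume that every zero of $\om_0$ at which $H\om_0\ge0$ has order less than $1/a$. Then the solution of \eqref{gclm} has a finite maximal existence time $T$, and
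\[
\int_0^T\|\om(t)\|_{L^\infty}\,dt=\infty .
\]
Moreover, there is a zero $\xi_*$ of $\om_0$ such that along its trajectory $X(\xi_*,t)$, defined by $X_t=au(X,t)$,
\begin{equation}\label{rate}
H\om(X(\xi_*,t),t)\ge\frac{2}{T-t},\qquad 0\le t<T .
\end{equation}
\end{theorem}

Simple zeros satisfy the hypothesis for all $0<a<1$. The case $a\le0$ is much easier, and we obtain the following consequence.

\begin{corollary}\label{generic}
The smooth mean-zero functions whose zeros are all simple form an open and dense subset of the smooth mean-zero functions on $\T$. Each of them leads to finite time blowup for every $a<1$. If $0<a<1$, so does every smooth datum that is sufficiently $C^1$-close to one of them, whether or not its mean vanishes.
\end{corollary}

The range $a<1$ is sharp, because $-\sin x$ is steady when $a=1$. Some condition on the zeros is also needed, at least for $a\ge1/2$, where \cite{HQS26} gives global smooth solutions for a class of odd data subject to conditions at the zeros.

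The main difficulty is the loss of sign information. For odd data with a fixed sign on $(0,\pi)$, the velocity has a fixed sign there too, and all particles move away from a known stagnation point. For general data the velocity has no sign, the zeros move, and we do not know in advance which zero will become singular.

Our argument is similar in spirit to the method of Hou, Shi and Wang \cite{HSW12}, who proved blowup for a 3D model without convection. They renormalize the stretched quantity by taking its logarithm, and find that the second time derivative is a nonlocal term with a definite sign after testing against a positive eigenfunction. A convexity inequality then closes the estimate. We work in the presence of convection, in three steps.

The first step is the renormalization. Along a trajectory, the time derivative of $\log|\om|$ is $H\om$, which is linear in $\om$. We work with
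\begin{equation}\label{ydef}
y(\xi,t)=\exp\Big(-\frac12\int_0^tH\om(X(\xi,s),s)\,ds\Big),
\end{equation}
so that $\om(X,t)=\om_0\,y^{-2}$ and $X_\xi=y^{-2a}$. For mean-zero data, two time derivatives give
\begin{equation}\label{intro-y}
y_{tt}=\Big(\frac{\om^2}{4}+\frac a2F\Big)y,\qquad F=H(u\om_x)-uH\om_x .
\end{equation}
The nonlocal term $F$ is nonnegative. In fact it is bounded below at \emph{every point} by the same quantity:
\begin{equation}\label{intro-F}
F(x,t)\ge E(t):=\sum_{n\ge1}\frac{|\hat\om(n,t)|^2}{n}.
\end{equation}

Blowup means that $y$ reaches zero, so for $a>0$ the sign of $F$ opposes blowup along each trajectory. The second step turns this sign to our advantage. By \eqref{intro-y} and \eqref{intro-F}, $y$ is strongly convex in time. A particle that is not compressed at time $t$ must then have been stretched exponentially at some earlier time. The circle has fixed length, so there are very few such particles. Let $\sigma(t)$ be the proportion of particles that are not compressed. They occupy a fixed fraction of the circle although $\sigma(t)$ is small. Since $|\om|^{-a}dx$ is transported by the flow, the vorticity must be large on much of this fraction.

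In the third step we test $\om$ against the first Dirichlet eigenfunction of an interval between two consecutive zeros. This converts the size of $|\om|$ into a bound $E\ge c\,\sigma^{-2\ep}$, where $\ep>0$ precisely because of the condition on the order of the zeros. We arrive at the closed estimate
\begin{equation}\label{intro-closed}
\sigma(t)\le C\exp\big(-\gamma\,(t-s)\,\sigma(s)^{-\ep}\big),\qquad s<t .
\end{equation}
It forces $\sigma$ to vanish in finite time, which cannot happen while the solution exists.

The same argument gives an explicit bound on the lifespan, allows a small nonzero mean, and applies to $H^1$ data. For the De Gregorio model it shows that every mean-zero $H^1$ datum with finitely many zeros, each of order less than one, blows up. We also prove that for $a\ge0$ the lifespan of a mean-zero solution is at least that of the model without convection, and that nowhere vanishing data are globally regular.

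Several ingredients come from earlier work. The inequality $F\ge0$ and the second order equation for $y$ are due to Bauer, Kolev and Preston \cite{BKP16}, who studied the case $a=-1/2$. Preston and Washabaugh \cite{PW18} used them to show that all nontrivial smooth mean-zero solutions blow up in that case. For negative $a$ the term $F$ drives $y$ to zero directly. The use of an inverse moment of $\om$ to prove blowup for $0<a<1$ is due to Hou, Qin and Song \cite{HQS26}. Bianchini and Elgindi \cite{BE24} used logarithms and Jensen's inequality for scalar stretching equations without transport. The new point here is that the uniform bound \eqref{intro-F}, combined with conservation of length, produces a singularity when $a>0$ and removes the need for any sign condition.

Many other authors have studied singularities of \eqref{gclm}. For $a<0$ we mention C\'ordoba--C\'ordoba--Fontelos \cite{CCF05} and Castro--C\'ordoba \cite{CC10}. For $a>0$, self-similar blowup was analyzed by Elgindi--Jeong \cite{EJ20}, Chen--Hou--Huang \cite{CHH21}, Huang--Qin--Wang--Wei \cite{HQWW24} and Huang--Li \cite{HL26}, mostly on the real line. On the circle, Chen \cite{Chen21} proved blowup for $a$ slightly below one and data near $-\sin x$, which need not be odd. In \cite{Chen25} he obtained a one-point blowup criterion and H\"older blowup for the De Gregorio model in a class of odd data.

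Our method does not identify a blowup profile. It also does not decide the fate of sign-changing data with large mean, or of data with a zero of order at least $1/a$ at which $H\om_0\ge0$.

The paper is arranged as follows. Section 2 contains the local theory and the renormalized equation. In Section 3 we prove a general blowup criterion and apply it to smooth and to $H^1$ data. Section 4 locates the singularity and completes the proof of Theorem \ref{main}. Section 5 treats nowhere vanishing data. The bound \eqref{intro-F} is proved in Appendix A.

\section{Properties of the gCLM model}

We write $f=\sum_n\hat f(n)e^{inx}$, so that $\widehat{Hf}(n)=-i\,\sgn(n)\hat f(n)$ and $\hat u(n)=-\hat\om(n)/|n|$ for $n\ne0$. The Lebesgue measure of a set $B$ is $|B|$. The mean
\[
\mu=\frac1{2\pi}\int_\T\om\,dx
\]
is constant in time, since $\frac{d}{dt}\int\om=(1+a)\int\om H\om=0$.

\subsection{Local well-posedness in $H^1$}

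The local theory is standard; see \cite{OSW08}. We recall it in the form that we need.

\begin{proposition}\label{local}
Let $a\in\mathbb{R}$ and $\om_0\in H^1(\T)$. Then \eqref{gclm} has a unique maximal solution
\[
\om\in C([0,T);L^2)\cap L^\infty_{\rm loc}([0,T);H^1).
\]
It is smooth if $\om_0$ is smooth. If $T<\infty$, then $\int_0^T\|\om\|_{L^\infty}dt=\infty$. Locally in time, $\om$ and $H\om$ are uniform limits of $\om^j$ and $H\om^j$, where the $\om^j$ are smooth solutions.
\end{proposition}

\begin{proof}
For smooth solutions, integration by parts and the Gagliardo--Nirenberg inequalities give
\begin{equation}\label{Hs}
\frac d{dt}\|\om\|_{H^s}\le C_s\big(\|\om\|_{L^\infty}+\|H\om\|_{L^\infty}\big)\|\om\|_{H^s},\qquad s=1,2,\dots
\end{equation}
The usual mollification scheme therefore produces smooth solutions, bounded in $H^1$, on a time interval of length $c/\|\om_0\|_{H^1}$. Any two $H^1$ solutions satisfy
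\begin{equation}\label{L2}
\frac d{dt}\|\om-\tilde\om\|_{L^2}\le C\big(\|\om\|_{H^1}+\|\tilde\om\|_{H^1}\big)\|\om-\tilde\om\|_{L^2},
\end{equation}
which gives uniqueness. If we mollify an $H^1$ datum, \eqref{L2} and interpolation show that the smooth solutions converge in $C_tH^{3/4}$. This gives existence and the last assertion. The integrated form of \eqref{Hs} with $s=1$ passes to the limit. Together with Gronwall's inequality and the bound
\[
\|H\om\|_{L^\infty}\le C(1+\|\om\|_{L^\infty})\log(e+\|\om\|_{H^1}),
\]
it gives the continuation criterion.
\end{proof}

\subsection{The renormalized equation}

Let $X_t=au(X,t)$ with $X(\xi,0)=\xi$. Since $u_x$ is continuous, $X(\cdot,t)$ is a $C^1$ diffeomorphism of $\T$. We call $\xi$ the label of the trajectory, and define $y>0$ by \eqref{ydef}. Then $y$ is $C^1$ in time, $y(\xi,0)=1$, and
\begin{equation}\label{lagr}
\om(X(\xi,t),t)=\om_0(\xi)\,y^{-2},\qquad X_\xi=y^{-2a}.
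\end{equation}
In particular, the zeros of $\om$ move with the flow. A change of variables gives two conservation laws:
\begin{equation}\label{cons}
\int_\T y^{-2a}\,d\xi=2\pi,\qquad
\int_{X(B,t)}|\om(x,t)|^{-a}\,dx=\int_B|\om_0(\xi)|^{-a}\,d\xi ,
\end{equation}
the second for $a>0$ and every measurable set $B$.

The following lemma is proved in Appendix A.

\begin{lemma}\label{comm}
Let $\om$ be smooth and real, and let $F=H(u\om_x)-uH\om_x$. Then
\[
F(x)\ge E:=\sum_{n\ge1}\frac{|\hat\om(n)|^2}{n}\qquad\text{for every }x\in\T .
\]
\end{lemma}

\begin{proposition}\label{ermakov}
For a smooth solution of \eqref{gclm} and any $a\in\mathbb{R}$,
\begin{equation}\label{yeq}
y_{tt}=\frac{\om_0^2}{4y^3}+\Big(\frac a2F(X,t)-\frac{\mu^2}4\Big)y .
\end{equation}
If $a\ge0$, then for every $H^1$ solution and every label $\xi$,
\begin{equation}\label{yineq}
y_{tt}\ge q(t)\,y,\qquad q(t)=\frac a2E(t)-\frac{\mu^2}4,
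\end{equation}
in the sense of distributions on $(0,T)$. The function $q$ is continuous and does not depend on $\xi$.
\end{proposition}

\begin{proof}
The classical identity $2H(fHf)=(Hf)^2-f^2$ holds for mean-zero $f$. Applying it to $f=\om-\mu$ and using $H^2f=-f$, we get
\[
2H(\om H\om)=(H\om)^2-\om^2+\mu^2 .
\]
Now apply $H$ to \eqref{gclm} and add $auH\om_x$ to both sides. The function $p=H\om(X,t)$ then satisfies
\[
p_t=\frac12\big(p^2-\om^2+\mu^2\big)-aF ,
\]
where $\om$ and $F$ are evaluated at $(X,t)$. Since $y_t=-py/2$, we have $y_{tt}=(p^2/4-p_t/2)\,y$. This and \eqref{lagr} give \eqref{yeq}.

For smooth solutions, \eqref{yineq} follows from \eqref{yeq} and Lemma \ref{comm}. Under the approximation in Proposition \ref{local}, the trajectories, the functions $y$ and the quantities $E$ and $\mu$ converge uniformly on short time intervals. So \eqref{yineq} holds for $H^1$ solutions as well. Finally, $E$ is continuous because $\om\in C([0,T);L^2)$.
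\end{proof}

\section{Blow-up of the gCLM model}

\subsection{A blow-up criterion}

By a \emph{nodal interval} of a continuous function with at least one zero, we mean a connected component of the set where it does not vanish. All our blowup results for $a>0$ follow from the next theorem.

\begin{theorem}\label{criterion}
Let $a>0$, and let $\om_0\in H^1(\T)$ be nonconstant and have at least one zero. Put $G=\{H\om_0>0\}$ and $g=|G|>0$. Assume that $G$ meets only a finite number $N$ of nodal intervals of $\om_0$, and that for some $b>a$
\[
m:=\Big(\frac1g\int_G|\om_0|^{-b}\,d\xi\Big)^{-1/b}>0 .
\]
Define
\[
\ep=\frac1a-\frac1b,\qquad
\Lambda=\frac{g^2m}{2000\cdot4^{1/a}N},\qquad
L=1+\log\frac{4^{1+a}\pi}{g}.
\]
If $|\mu|\le\min(1,\sqrt a)\,\Lambda$, then the solution of \eqref{gclm} blows up no later than
\[
T^*=\frac{2L}{a^{3/2}\Lambda\,(1-e^{-\ep})^2}.
\]
\end{theorem}

For the proof we introduce the labels in $G$ that are not strongly compressed at time $t$, and their proportion:
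\begin{equation}\label{Bdef}
B_t=\{\xi\in G:\ X_\xi(\xi,t)\ge1/2\},\qquad \sigma(t)=\frac{|B_t|}{g}\in[0,1].
\end{equation}
We first show that $E$ is large when $\sigma$ is small.

\begin{lemma}\label{amplitude}
Under the assumptions of Theorem \ref{criterion}, we have for all $0\le t<T$
\begin{equation}\label{qlower}
\sigma(t)>0,\qquad q(t)\ge\frac a4\,\Lambda^2\sigma(t)^{-2\ep}.
\end{equation}
\end{lemma}

\begin{proof}
We first prove \eqref{qlower} at a time $t$ for which $y(\xi,\cdot)$ is convex on $[0,t]$ for every $\xi$. This condition is empty when $t=0$.

If $\xi\notin G$, then $y_t(\xi,0)=-\frac12H\om_0(\xi)\ge0$. By convexity $y(\xi,t)\ge1$, so $X_\xi\le1$. Hence
\[
|X(\T\setminus G,t)|\le2\pi-g,\qquad |X(G\setminus B_t,t)|\le g/2 .
\]
The set $A=X(B_t,t)$ therefore satisfies $|A|\ge g/2$. In particular $\sigma=\sigma(t)>0$.

Since $1-a/b=a\ep$, the second law in \eqref{cons} and H\"older's inequality give
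\[
\int_A|\om|^{-a}dx=\int_{B_t}|\om_0|^{-a}d\xi\le|B_t|^{1-a/b}\big(g\,m^{-b}\big)^{a/b}=g\,m^{-a}\sigma^{a\ep}.
\]
Put $\kappa=4^{-1/a}m\,\sigma^{-\ep}$. By Chebyshev's inequality, the part of $A$ where $|\om|<\kappa$ has measure at most $g/4$. So
\[
S=\{x\in A:\ |\om(x,t)|\ge\kappa\}\qquad\text{satisfies}\qquad|S|\ge g/4 .
\]

By \eqref{lagr}, $S$ is covered by $N$ nodal intervals $I_1,\dots,I_N$ of $\om(\cdot,t)$. The Cauchy--Schwarz inequality gives
\[
\sum_{j=1}^N\frac{|S\cap I_j|^2}{|I_j|}\ge\frac{|S|^2}{2\pi}\ge\frac{g^2}{32\pi}.
\]
Choose one of them, $I=(x_0,x_0+\ell)$, for which $\delta=|S\cap I|$ satisfies $\delta^2/\ell\ge g^2/(32\pi N)$. Our test function is the first Dirichlet eigenfunction of $I$:
\[
\phi(x)=\sin\frac{\pi(x-x_0)}{\ell}\quad\text{on }I,\qquad\phi=0\quad\text{on }\T\setminus I .
\]
On $I$ we have $\phi\ge2d/\ell$, where $d$ is the distance to the endpoints of $I$. The integral of $d$ over any subset of $I$ of measure $\delta$ is at least $\delta^2/4$. Since $\om$ has one sign on $I$, we obtain
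\begin{equation}\label{testlow}
\Big|\int_\T\om\phi\,dx\Big|\ge\kappa\,\frac{\delta^2}{2\ell}\ge\frac{g^2\kappa}{64\pi N}=\frac{2000}{64\pi}\,\Lambda\sigma^{-\ep}\ge9\Lambda\sigma^{-\ep}.
\end{equation}

On the other hand, $\int\phi\le4$ and $\|\phi\|_{L^2}\|\phi'\|_{L^2}=\pi/2$, whatever the length of $I$. Thus
\[
\sum_{n\ge1}n|\hat\phi(n)|^2\le\frac1{4\pi}\|\phi\|_{L^2}\|\phi'\|_{L^2}=\frac18 ,
\]
and Parseval's identity gives
\begin{equation}\label{testup}
\Big|\int_\T\om\phi\,dx\Big|\le4|\mu|+4\pi\sum_{n\ge1}|\hat\om(n)||\hat\phi(n)|\le4|\mu|+\sqrt2\,\pi E^{1/2}\le4\Lambda\sigma^{-\ep}+5E^{1/2}.
\end{equation}
Comparing \eqref{testlow} with \eqref{testup}, we find $E\ge\Lambda^2\sigma^{-2\ep}$. Since $\mu^2\le a\Lambda^2$ and $\sigma\le1$, this proves \eqref{qlower} at time $t$.

It remains to verify the convexity. By the case $t=0$, we have $q(0)>0$. Suppose that $q$ has a first zero $t_1<T$. By \eqref{yineq}, every $y(\xi,\cdot)$ is convex on $[0,t_1]$. Then \eqref{qlower} holds at $t_1$, which contradicts $q(t_1)=0$. So $q>0$ on $[0,T)$, and the convexity holds throughout.
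\end{proof}

Next we show that a large $q$ makes $\sigma$ decay rapidly.

\begin{lemma}\label{decay}
Under the assumptions of Theorem \ref{criterion}, $\sigma$ is nonincreasing. With $\gamma=\frac12a^{3/2}\Lambda$, we have
\begin{equation}\label{closed}
\sigma(t)\le\exp\big(L-1-\gamma\,(t-s)\,\sigma(s)^{-\ep}\big),\qquad0\le s<t<T .
\end{equation}
\end{lemma}

\begin{proof}
Let $R=2^{1/(2a)}>1$, so that $B_t=\{\xi\in G:\ y(\xi,t)\le R\}$. Fix $\xi\in B_t$. The function $y(\xi,\cdot)$ is convex, equals $1$ at time $0$, and is at most $R$ at time $t$. Hence $y\le R$ on $[0,t]$. This shows that $B_t\subset B_s$ for $s<t$, so $\sigma$ is nonincreasing.

By \eqref{yineq} and \eqref{qlower}, it follows that on $[s,t]$
\[
y_{tt}\ge\lambda^2y,\qquad\lambda=\frac{\sqrt a}{2}\,\Lambda\,\sigma(s)^{-\ep}.
\]
Let $t_*=(s+t)/2$. We compare $y$ with
\[
\bar y(\tau)=R\,\frac{\cosh\lambda(\tau-t_*)}{\cosh\big(\lambda(t-s)/2\big)} .
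\]
The difference $y-\bar y$ is nonpositive at $\tau=s$ and $\tau=t$, and it is convex wherever it is positive. So $y\le\bar y$ on $[s,t]$, and in particular
\[
y(\xi,t_*)\le2R\,e^{-\lambda(t-s)/2},\qquad\xi\in B_t .
\]
We insert this into the conservation of length at the intermediate time $t_*$:
\[
2\pi\ge\int_{B_t}y(\xi,t_*)^{-2a}\,d\xi\ge g\,\sigma(t)\cdot\frac{1}{2\cdot4^{a}}\,e^{a\lambda(t-s)} .
\]
Since $e^{L-1}=4^{1+a}\pi/g$ and $a\lambda=\gamma\,\sigma(s)^{-\ep}$, this is \eqref{closed}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Suppose that $T>T^*$. Define
\[
t_0=0,\qquad t_{n+1}=t_n+\frac{n+L}{\gamma}\,e^{-\ep n}.
\]
Because $L\ge1$, all these times satisfy
\[
t_n\le\frac L\gamma\sum_{j\ge0}(j+1)e^{-\ep j}=T^* .
\]
We have $\sigma(t_0)=1$. If $\sigma(t_n)\le e^{-n}$, then \eqref{closed} gives
\[
\sigma(t_{n+1})\le\exp\big(L-1-(n+L)\big)=e^{-(n+1)} .
\]
By induction and monotonicity, $\sigma(T^*)\le e^{-n}$ for every $n$. Thus $\sigma(T^*)=0$, contrary to Lemma \ref{amplitude}. We conclude that $T\le T^*$.
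\end{proof}

\subsection{Blow-up from smooth data}

We now prove the first assertion of Theorem \ref{main}. The bound \eqref{rate} is proved in Section 4.

\medskip
\begin{proof}[Proof of finite time blowup in Theorem \ref{main}]
The hypothesis excludes $\om_0\equiv0$. Since $\mu=0$, the datum is nonconstant and has a zero. On the compact set $\overline G$ we have $H\om_0\ge0$. So every zero of $\om_0$ in $\overline G$ has finite order, and is therefore isolated among all the zeros. It follows that there are finitely many of them, and that each point of $\overline G$ has a neighborhood meeting at most two nodal intervals. By compactness, $N<\infty$.

Let $k<1/a$ be a positive integer that bounds the orders of these zeros, and choose $b$ with $a<b<1/k$. Then $|\om_0|^{-b}$ is integrable on $G$, so $m>0$. Theorem \ref{criterion} gives $T<\infty$, and Proposition \ref{local} gives $\int_0^T\|\om\|_{L^\infty}dt=\infty$.
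\end{proof}

For completeness we include the case $a\le0$. The argument is essentially that of \cite{CLM85,BKP16,PW18}.

\begin{proposition}\label{negative}
If $a\le0$, then every smooth mean-zero datum $\om_0\not\equiv0$ leads to finite time blowup.
\end{proposition}

\begin{proof}
The function $H\om_0+i\om_0=2i\sum_{n<0}\hat\om_0(n)e^{inx}$ is the boundary value of a nonconstant antiholomorphic function on the unit disc that vanishes at the center. By the open mapping theorem, the largest real number in the image of the closed disc is positive and is attained on the circle. Thus there is a label $\xi$ with $\om_0(\xi)=0$ and $H\om_0(\xi)>0$. For this label, \eqref{yeq} and $F\ge0$ give $y_{tt}\le0$, while $y_t(0)=-\frac12H\om_0(\xi)<0$. Since $y$ stays positive on $[0,T)$, we must have $T\le2/H\om_0(\xi)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{generic}]
Having only simple zeros is an open condition in $C^1$. For any smooth $\om_0$, the map
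\[
(x,s_1,s_2)\mapsto\om_0(x)+s_1\cos x+s_2\sin x
\]
is a submersion. By the parametric transversality theorem, this function of $x$ has only simple zeros for almost every $(s_1,s_2)$. This proves density. Blowup follows from the first assertion of Theorem \ref{main} for $0<a<1$, and from Proposition \ref{negative} for $a\le0$.

Finally, let $0<a<1$, fix $b\in(a,1)$, and let $\om_0$ have zero mean and simple zeros. A datum $\tilde\om_0$ that is close enough to $\om_0$ in $C^1$ has the same number of zeros. It satisfies $|\tilde\om_0|\ge c\,\mathrm{dist}(\cdot,\{\tilde\om_0=0\})$ with a uniform $c>0$, and $H\tilde\om_0$ is uniformly close to $H\om_0$. On a small $C^1$ neighborhood of $\om_0$, therefore, $N$ is bounded above, while $g$, $m$ and $\Lambda$ are bounded below by positive constants. The mean of $\tilde\om_0$ tends to zero as the neighborhood shrinks, so Theorem \ref{criterion} applies.
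\end{proof}

\subsection{Blow-up of the De Gregorio model from $H^1$ data}

Theorem \ref{criterion} does not require $a<1$. For larger $a$ it applies to data whose zeros have fractional order.

\begin{corollary}\label{DG}
Let $1\le a<2$. Let $\om_0\in H^1(\T)$ have zero mean and a finite zero set $Z$. Assume that
\[
|\om_0(x)|\ge c\,\mathrm{dist}(x,Z)^\alpha
\]
for some $c>0$ and $0<\alpha<1/a$. Then the solution of \eqref{gclm} blows up in finite time.
\end{corollary}

\begin{proof}
Apply Theorem \ref{criterion} with $a<b<1/\alpha$.
\end{proof}

\begin{remark}
Such data exist for every $\alpha\in(1/2,1/a)$, for example $\om_0=\sgn(\sin x)|\sin x|^\alpha$. For $a=1$, Chen \cite{Chen25} constructed odd data of this kind of regularity that blow up. Corollary \ref{DG} shows that the behavior at the zeros is enough by itself.
\end{remark}

\section{Location of the singularity}

In this section we show that, as in the model without convection, a singularity can only form at a zero of the vorticity. We write $r^+=\max(r,0)$ and $r^-=\max(-r,0)$.

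\begin{lemma}\label{closest}
Let $c\ne0$. Let $Y>0$ be a $C^2$ function on $[0,S)$ with $Y(0)=1$ and $Y''\ge c^2/(4Y^3)$. Then
\[
\frac{c^2}{Y^2}\le c^2+4\big(Y'(0)^-\big)^2\qquad\text{on }[0,S).
\]
\end{lemma}

\begin{proof}
The function $Y$ is convex. If $Y'(0)\ge0$, then $Y\ge1$ and the claim is clear. Otherwise, as long as $Y'<0$,
\[
\Big(4(Y')^2+\frac{c^2}{Y^2}\Big)'=8Y'\Big(Y''-\frac{c^2}{4Y^3}\Big)\le0 ,
\]
which gives the bound on that interval. After $Y'$ reaches zero, $Y$ is nondecreasing and the bound persists.
\end{proof}

\begin{theorem}\label{location}
Let $a\ge0$, and let $\om_0\in C^\infty(\T)$ have zero mean. If $\om_0(\xi)\ne0$, then
\begin{equation}\label{trajbound}
|\om(X(\xi,t),t)|\le\frac{\om_0(\xi)^2+\big(H\om_0(\xi)^+\big)^2}{|\om_0(\xi)|},\qquad0\le t<T .
\end{equation}
If $T<\infty$, then there is a zero $\xi_*$ of $\om_0$ for which \eqref{rate} holds.
\end{theorem}

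\begin{proof}
Since $\mu=0$ and $aF\ge0$, equation \eqref{yeq} gives $y_{tt}\ge\om_0^2/(4y^3)$. Lemma \ref{closest} with $c=\om_0(\xi)$, together with \eqref{lagr}, yields \eqref{trajbound}.

Let $T<\infty$. By Proposition \ref{local}, there are labels $\xi_n$ and times $t_n\to T$ such that
\[
|\om(X(\xi_n,t_n),t_n)|\to\infty .
\]
We may assume that $\xi_n\to\xi_*$. By \eqref{trajbound} we have $\om_0(\xi_*)=0$, and by \eqref{lagr} we have $y(\xi_n,t_n)\to0$. Fix $t<T$. Convexity gives
\[
y(\xi_n,t_n)\ge y(\xi_n,t)+(t_n-t)\,y_t(\xi_n,t).
\]
Letting $n\to\infty$, we obtain $y(\xi_*,t)+(T-t)\,y_t(\xi_*,t)\le0$. Since $H\om(X,t)=-2y_t/y$, this is \eqref{rate}.
\end{proof}

The proof of Theorem \ref{main} is now complete.

\begin{remark}
Setting $t=0$ in \eqref{rate} shows that, for $\om_0\not\equiv0$,
\[
T\ge\frac{2}{\max\{H\om_0(\xi):\ \om_0(\xi)=0\}} .
\]
The right hand side is the exact blowup time for $a=0$ \cite{CLM85}. So convection with $a>0$ never shortens the life of a mean-zero solution. By Corollary \ref{generic}, convection with $a<1$ cannot make it infinite for generic data.
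\end{remark}

\section{Global regularity of the model with nowhere vanishing data}

The restriction on the mean in Theorem \ref{criterion} is related to the following result, which shows that a zero is necessary for blowup. For $a=0$ it can be read off from the explicit solution. For $a=1$, global regularity for data of one sign was proved by Lei, Liu and Ren \cite{LLR20}.

\begin{theorem}\label{global}
Let $a\ge0$. If $\om_0\in C^\infty(\T)$ has no zeros, then the solution of \eqref{gclm} is smooth for all time.
\end{theorem}

\begin{proof}
Here $\mu\ne0$. Suppose that $T<\infty$. By \eqref{lagr}, the solution has no zeros at any time before $T$. We may therefore restart it from a time close to $T$, and assume that $|\mu|T<\pi/2$. Define
\[
\rho(t)=\cos\frac{\mu t}2\ge\frac1{\sqrt2},\qquad s=\frac2\mu\tan\frac{\mu t}2,\qquad y(\xi,t)=\rho(t)\,Y(s).
\]
Since $ds/dt=\rho^{-2}$, we have $y_{tt}+\frac{\mu^2}4y=\rho^{-3}Y''$. Equation \eqref{yeq} and $aF\ge0$ then give
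\[
Y''\ge\frac{\om_0^2}{4Y^3},\qquad Y(0)=1,\qquad Y'(0)=-\frac12H\om_0 .
\]
By Lemma \ref{closest} and \eqref{lagr},
\[
|\om(X(\xi,t),t)|=\frac{|\om_0|}{\rho^2Y^2}\le2\,\frac{\om_0^2+(H\om_0)^2}{|\om_0|},\qquad0\le t<T .
\]
The right hand side is bounded on $\T$, which contradicts Proposition \ref{local}.
\end{proof}

\begin{remark}
For $0<a<1$, the datum $\om_0=\mu+\cos x$ blows up when $|\mu|$ is small, by Corollary \ref{generic}. It is globally regular when $|\mu|>1$, by Theorem \ref{global}. We do not know whether every smooth datum with a simple zero blows up.
\end{remark}

\renewcommand{\theequation}{A-\arabic{equation}}
\setcounter{equation}{0}
\section*{Appendix A.}

\begin{proof}[Proof of Lemma \ref{comm}]
We first derive the sum of squares formula of Bauer, Kolev and Preston \cite{BKP16}. Since $\widehat{\om_x}(n)=-in|n|\hat u(n)$ and $H\om_x=u_{xx}$, we have
\[
F(x)=\sum_{j,n\in\mathbb{Z}}n^2\big(1-\sgn(n)\,\sgn(j+n)\big)\,\hat u(j)\hat u(n)\,e^{i(j+n)x}.
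\]
The coefficient vanishes unless $j$ and $n$ have opposite signs and $|j|\ge|n|$. In that case it equals $2n^2$ if $|j|>|n|$, and $n^2$ if $|j|=|n|$. Since $u$ is real, it follows that
\[
F(x)=2\sum_{j,n\ge1}\min(j,n)^2\,\hat u(j)\overline{\hat u(n)}\,e^{i(j-n)x}.
\]
Now $\min(j,n)^2=\sum_{k=1}^{\min(j,n)}(2k-1)$. Therefore
\begin{equation}\label{squares}
F(x)=2\sum_{k\ge1}(2k-1)|\psi_k(x)|^2,\qquad\psi_k(x)=\sum_{j\ge k}\hat u(j)e^{ijx}.
\end{equation}
All these sums converge absolutely because $u$ is smooth.

For every $x$ we have $|\hat u(k)|=|\psi_k(x)-\psi_{k+1}(x)|$. Hence, by \eqref{squares},
\[
E=\sum_{k\ge1}k|\hat u(k)|^2\le2\sum_{k\ge1}k\big(|\psi_k(x)|^2+|\psi_{k+1}(x)|^2\big)=2\sum_{k\ge1}(2k-1)|\psi_k(x)|^2=F(x),
\]
as claimed.
\end{proof}

\end{document}
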